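\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\Bbbk}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}

\title{Distinct triangles in three-dimensional space\\ over finite fields and over the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $N$ points in three-dimensional space determine at least $N^{2-o(1)}$ pairwise non-congruent triangles. The exponent is best possible, and the estimate contains the Erd\H{o}s distance exponent $2/3$. In $\R^3$ it holds for every set. In characteristic $p>2$ it holds for $N\le p^{3/2-\epsilon}$, provided that the set is not concentrated on planes, on curves or in isotropic directions. We also show that for $k\ge3$ the Erd\H{o}s--Falconer exponent for $(k+1)$-point configurations in $\F_p^3$ is exactly $3-2/k$.
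\end{abstract}

\tableofcontents

\section{Introduction}

A cubical grid of $N$ points in $\R^d$, $d\ge3$, determines about $N^{2/d}$ distances, and Erd\H{o}s's problem \cite{Er} is to show that no set determines substantially fewer. Guth and Katz \cite{GK} found the exponent in the plane. Tidor, Yu and Zakharov \cite{TYZ} recently obtained $N^{2/3-o(1)}$ in $\R^3$, and the preprint \cite{OAI} gives $c_dN^{2/d}$ for all $d\ge3$.

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$, and $X\lessapprox Y$ if $X\le C_\epsilon N^{\epsilon}Y$ for every $\epsilon>0$.

Iosevich and Rudnev \cite{IR} transferred the problem to finite fields. They conjectured the same exponent $2/d$ for sets of at most about $q^{d/2}$ points in $\F_q^d$. This paper concerns a stronger statement in dimension three. Let $\F$ be a field of characteristic $p\ne2$, where $p=\infty$ in characteristic zero, and put $\|x\|=x_1^2+x_2^2+x_3^2$. For a set $E\subset\F^3$ of $N$ points let
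$$\Delta(E)=\{\|x-y\|:x,y\in E\},\qquad \T(E)=\{(\|x-y\|,\|y-z\|,\|z-x\|):x,y,z\in E\}.$$
Translation invariance shows that the grid has $\#\T(E)\lesssim N^2$. The best estimate one can hope for is therefore
\begin{equation}\label{goal}\#\T(E)\gtrapprox N^2.\end{equation}
Since $\#\T(E)\le(\#\Delta(E))^3$, it implies $\#\Delta(E)\gtrapprox N^{2/3}$. It also says that when this last bound is attained, the three sides of a triangle vary almost independently. Over $\F_p$ the estimate (\ref{goal}) can only hold for $N\lessapprox p^{3/2}$, which is the range in the conjecture of Iosevich and Rudnev.

\subsection{Statement of results}

Lines, planes and curves are taken over the algebraic closure of $\F$. A line is \emph{isotropic} if its direction $v$ satisfies $\|v\|=0$, and a plane is isotropic if its normal does. Let $M(E)$ and $S(E)$ be the largest numbers of points of $E$ on an isotropic line and on an isotropic plane.

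\begin{theorem}\label{main}
For $\epsilon>0$ and $C\ge1$ there is $c>0$ with the following property. Let $E\subset\F^3$ have $N$ points, where $N^{1+\epsilon}\le p^{3/2}$. Suppose that
\begin{enumerate}
\item[(i)] every plane contains at most $CN^{1-\epsilon}$ points of $E$;
\item[(ii)] every algebraic curve of degree $\delta$ contains at most $C\delta N^{2/3}$ points of $E$;
\item[(iii)] $M(E)S(E)\le CN$.
\end{enumerate}
Then $\#\T(E)\ge cN^{2-\epsilon}$.
\end{theorem}

Every Cartesian cube satisfies (i)--(iii) for small $\epsilon$. Passing to a subset when necessary, we obtain the following.

\begin{corollary}
If $E=A\times A\times A$ with $A\subset\F$ finite, then $\#\T(E)\gtrapprox\min\{(\#A)^6,p^3\}$.
\end{corollary}

In Euclidean space no hypothesis is needed.

\begin{theorem}\label{real}
Every set $E$ of $N$ points in $\R^3$ satisfies $\#\T(E)\gtrapprox N^2$.
\end{theorem}

For arbitrary subsets of $\F_p^3$ the isotropic directions cannot be ignored, and they determine the size needed for a positive proportion of all configurations. Let $\T_k(E)$ be the set of classes of $E^{k+1}$ under the rigid motions of $\F_p^3$. For $k\ge3$ the whole space has about $p^{3k-3}$ classes.

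\begin{theorem}\label{large}
Let $k\ge3$ and $\epsilon>0$. If $p$ is an odd prime and $E\subset\F_p^3$ has at least $p^{3-\frac2k+\epsilon}$ points, then $\#\T_k(E)\ge c_{k,\epsilon}\,p^{3k-3}$.
\end{theorem}

\begin{remark}
Section \ref{examples} shows that the exponent $3-2/k$ is sharp and that (iii) cannot be omitted from Theorem \ref{main}. We do not know whether (i) and (ii) are needed. We prove nothing about triangles in dimensions $d\ge4$.
\end{remark}

\subsection{Related work}

The planar Euclidean case of (\ref{goal}) was deduced from \cite{GK} by Rudnev \cite{Ru}. We use it in the following form: a set of $n$ points in $\R^2$ contains $O(n^4)$ pairs of congruent ordered triples. Simplices over finite fields were first studied by Hart and Iosevich \cite{HI}. Bennett, Hart, Iosevich, Pakianathan and Rudnev \cite{BHIPR} obtained Theorem \ref{large} with the exponent $3-\frac2{k+1}$.

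We use Lewko's theorem \cite{Le} (see also \cite{MX}) that $m$ points and $n$ lines in a plane over any field have
\begin{equation}\label{ST}O\big((mn)^{2/3}+m+n+mn/p\big)\end{equation}
incidences. Building on it and on Koll\'ar's work \cite{Ko}, Pham, Shen, Tran and Xue \cite{PSTX} proved a Guth--Katz theorem in large characteristic and the Erd\H{o}s--Falconer conjecture, up to logarithms, in even dimensions over prime fields.

Several ideas below are borrowed. The passage to rigid motions is due to Elekes and Sharir \cite{ES}. Interpolation on flats of motions, and the need to control cones and very rich motions, belong to the Euclidean arguments of \cite{TYZ,OAI}. Proposition \ref{jumps} is a form of the approximate complete intersections of \cite{Wa,TYZ}. Giving the slope variable a degree of its own is Lewko's idea, and a Wronskian is used with it in \cite{PSTX}. Proposition \ref{planar} is a variant of the Guth--Katz theorem. The bookkeeping is Hrushovski's coarse dimension \cite{Hr}, as used in \cite{BB}.

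The plan is as follows. Two congruent triangles give three points $z_0,z_1,z_2$ of $E\times E$ whose differences are isotropic in six-dimensional space. We show that $z_0$ has at most about $N^{4/3}$ relevant neighbours, and that their directions are cut out by polynomials of degree about $N^{2/3}$. These directions lie on a four-dimensional quadric, where Proposition \ref{planar} applies. What remains are the motions matching more than $N^{2/3}$ points, which are counted sharply in Proposition \ref{rich}.

\section{Entropy of finite configurations}

Each estimate is proved by contradiction from a sequence of counterexamples. From now on a letter denotes a sequence indexed by the counterexamples, and an assertion is true if it holds on a member of a fixed non-principal ultrafilter. Let $\kk$ be the algebraic closure of $\F$, let $s\to\infty$ be an integer parameter, and put
$$\lg x=\lim\frac{\log x}{\log s}.$$

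Points, polynomials, varieties and finite sets of these are coded as hereditarily finite sets over $\kk$. These form a first-order structure in a finite alphabet, with membership, the field operations, a well-ordering, and constants for $E$ and $s$. An object is \emph{simple over $c$} if it is defined from $c$ by a formula of length $o(\log s)$. Thus any fixed recipe applied to simple objects gives a simple object. The recipe may choose the first object with a given property, and it may use integers of size $s^{o(1)}$. Numerical thresholds of size $s^{O(1)}$ are always rounded to powers of two, which makes them simple. Define
$$K(a|c)=\inf\{\lg\#X:\ X\text{ is finite and simple over }c,\ a\in X\},$$
and omit $c$ when there is no parameter. A diagonal argument shows that this infimum is attained when it is finite, as are the similar infima below.

\begin{lemma}\label{entropy}
For objects of finite entropy the following hold.
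\begin{enumerate}
\item[(a)] $K(a|c)=0$ if and only if $a$ is simple over $c$. Also $K(a|b,c)\le K(a|c)$.
\item[(b)] $K(a,b|c)=K(a|c)+K(b|a,c)$.
\item[(c)] A non-empty finite set $X$ contains an element $a$ with $K(a|c)\ge\lg\#X$. We call it \emph{generic} over $c$.
\item[(d)] If $X\ni a$ is a simple finite set and $\phi$ is a simple map on $X$, there is $a'\in X$ with $\phi(a')=\phi(a)$, $K(a'|a)\ge K(a|\phi(a))$ and $K(a')\ge K(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), an element of a set of size $s^{o(1)}$ is defined by its position in the well-ordering.

For (b), let $a\in X$ and $b\in Y_a$, where $Y_a$ is defined from $(a,c)$ by a short formula. The pairs $(a',b')$ such that $a'\in X$ and the same formula defines a set $Y_{a'}\ni b'$, no larger than the rounded size of $Y_a$, form a simple set. This gives one inequality. Conversely, let $(a,b)$ lie in a simple set $Z$. The fibre $Z_a$ is simple over $a$, and there are $O(\#Z/\#Z_a)$ elements whose fibres are as large, up to rounding.

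For (c), let $B$ be the size of the alphabet. Choose $a$ outside all sets of size at most $(3B)^{-\ell}\#X$ that are defined from $c$ by a formula of length $\ell$, for every $\ell\ge1$. For (d), take $a'$ generic over $a$ in the fibre of $\phi$, and use (b).
\end{proof}

Everything in the next three sections may be done over a parameter. Until Section \ref{largesec} we assume that $\lg p>1$.

\section{Entropy and the degrees of equations}

Let $\zeta\in\kk^m$ with $K(\zeta)<\infty$. Give the variables weights $w_j$ that are powers of two, with $\omega_j=\lg w_j<\infty$. Unless stated otherwise, all weights equal one. The \emph{level} of a polynomial $F$ is $\lg\deg_wF$, where $\deg_w$ is the weighted degree. A \emph{system of level $\lambda$} for $\zeta$ is a simple finite set of polynomials vanishing at $\zeta$, whose largest weighted degree $D$ satisfies $\lg D\le\lambda$.

Let $\lambda_c$ be the least $\lambda\ge0$ for which the zero set of some system of level $\lambda$ has codimension at least $c$ at $\zeta$. We call $\lambda_1\le\dots\le\lambda_m$ the \emph{jumps} of $\zeta$, and write $c(\lambda)=\#\{j:\lambda_j\le\lambda\}$.

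We use two bounds for the Hilbert function $H_X$ of a variety $X\subset\kk^m$ of pure dimension $e$. By Chardin \cite{Ch}, $H_X(L)\lesssim L^e\deg X$. By Chardin and Philippon \cite{CP}, $H_X(L)\gtrsim L^e\deg X$ if $X$ is a union of components of the zero set of $m-e$ polynomials of degree at most $L/2m$. The constants depend only on $m$.

Let $\sigma$ raise the $j$th coordinate to the power $w_j$. Pulling back by $\sigma$ gives the \emph{weighted B\'ezout inequality}: polynomials $G_1,\dots,G_m$ have at most $\prod\deg_wG_j/\prod w_j$ isolated common zeros, counted with multiplicity.

\begin{proposition}\label{jumps}
\begin{enumerate}
\item[(a)] $\sum\lambda_j=K(\zeta)+\sum\omega_j$.
\item[(b)] If all weights equal one, every simple variety $X\ni\zeta$ of pure codimension $c$ satisfies $\lg\deg X\ge\lambda_1+\dots+\lambda_c$.
\item[(c)] There are simple polynomials $F_1,\dots,F_m$, of levels at most $\lambda_1,\dots,\lambda_m$, that vanish at $\zeta$ and have independent differentials there.
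\end{enumerate}
\end{proposition}

\begin{proof}
Translate so that no coordinate of $\zeta$ vanishes. By taking suitable linear combinations in turn, we find simple $G_1,\dots,G_m$ of levels at most $\lambda_1,\dots,\lambda_m$ such that each $V_c=\{G_1=\dots=G_c=0\}$ has codimension $c$ at $\zeta$. Let $\delta_c$ be the least value of $\lg\deg\sigma^{-1}X$ over simple varieties $X\ni\zeta$ of pure codimension $c$. Then $\delta_0=0$ and $\delta_m=K(\zeta)+\sum\omega_j$. We claim that the minimum
$$h(\lambda)=\min_{c'}\big(\delta_{c'}+(m-c')\lambda\big)$$
is attained at $c=c(\lambda)$.

Let $X$ attain $\delta_{c'}$, with no component inside a coordinate hyperplane. Take a simple $L\ge2m\max_{j\le c}\deg_wG_j$ with $\lg L=\lambda$. Let $I$ be the space of polynomials of weighted degree at most $L$ that vanish on $X$. Let $Y$ be the union of the components of $V_c$ of codimension $c$ on which $I$ vanishes. It is simple, and it contains $\zeta$ by the definition of $c(\lambda)$. Splitting a polynomial into eigenvectors for the covering group of $\sigma$ shows that every polynomial of degree at most $L$ vanishing on $\sigma^{-1}X$ vanishes on $\sigma^{-1}Y$. The two Hilbert function bounds now give the claim.

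Since $h$ is continuous and $h(0)=0$, we obtain $h(\lambda)=\sum_j\min(\lambda,\lambda_j)$. Large $\lambda$ gives (a), and $\lambda=\lambda_c$ gives (b).

Let $\mu$ be the multiplicity of $\zeta$ as a zero of $(G_1,\dots,G_m)$. The isolated zeros of comparable multiplicity form a simple set, so (a) and the weighted B\'ezout inequality give $\lg\mu=0$. In particular $\mu<p$. Suppose that $F_1,\dots,F_{c-1}$ have been found, and let $Z$ be the smooth germ that they define. The zero set of $G_{c+1},\dots,G_m$ on $Z$ has positive dimension. Hence some $G_j$ with $j\le c$ vanishes on $Z$ to an order $r\le\mu$, since otherwise the multiplicity would exceed $\mu$.

Choose local parameters on $Z$ among the coordinates. After multiplication by a Jacobian minor of $F_1,\dots,F_{c-1}$, the corresponding vector fields have minors as coefficients. Applying $r-1$ suitable ones to $G_j$ gives a polynomial $F_c$ of order exactly one on $Z$. As $\lg\mu=0$, it is simple and has level at most $\lambda_c$.
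\end{proof}

Let $Y_\lambda(\zeta)$ be the irreducible component through $\zeta$ of $\{F_1=\dots=F_{c(\lambda)}=0\}$. It is smooth at $\zeta$ and simple over $\zeta$. By the definition of $c(\lambda)$,
\begin{equation}\label{vanish}\text{every system of level $\lambda$ for $\zeta$ vanishes on }Y_\lambda(\zeta).\end{equation}
With unit weights, $K(\zeta)=\int_0^\infty\dim Y_\lambda(\zeta)\,d\lambda$, and for $X$ as in (b),
\begin{equation}\label{bezout}K(\zeta)\le\lg\deg X+\lambda_{c+1}+\dots+\lambda_m.\end{equation}
We call $\zeta$ \emph{isolated} if all its jumps for unit weights are at most $1$. For a projective point this is understood in an affine chart.

\section{Generic projections}

Let $d\in\{2,3\}$. For $z=(x,y)$ put $\pi_Az=y-Ax$, where $A$ ranges over a space $\A$ of matrices. There are two cases.
\begin{itemize}
\item In the \emph{full case}, $x\in\kk^2$, $y\in\kk^{d-2}$, and $\A$ consists of all matrices.
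\item In the \emph{skew case}, $x,y\in\kk^d$, and $\A$ consists of the skew-symmetric matrices.
\end{itemize}
Let $n_x$ be the number of coordinates of $x$.

In the skew case we use the quadratic form $\Phi(z)=x\cdot y$. A \emph{maximal flat} is a translate of a totally isotropic subspace of dimension $d$. These subspaces form two families, and the kernels of the $\pi_A$ are a dense open part of one of them. The special orthogonal group is transitive on the projective quadric $\Phi=0$, which has dimension $2d-2$. Therefore
\begin{equation}\label{miss}\text{a projective variety of dimension at most $d-2$ misses $\mathbb P(\ker\pi_A)$ for general $A$.}\end{equation}
In the full case the same holds with $d-3$ in place of $d-2$. In the skew case, apply (\ref{miss}) to the isotropic vectors of the orthogonal complement of a subspace $T$. This gives
\begin{equation}\label{nondom}\dim T\ge d\ \text{ and }\ \pi_AT\ne\kk^d\text{ for all }A\quad\Longrightarrow\quad T\text{ is maximal isotropic.}\end{equation}

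Let $z$ be isolated, with jumps $\lambda_j$, and let $0<\omega<2$. Write a polynomial $f(A,z)$ as $F(A,b,x)$, where $b=\pi_Az$. Give $A$ and $b$ weight one, and give $x$ a weight $w$ with $\lg w=\omega$. Take $A^*$ generic over $z$ in a simple grid in $\A$ with $s^4$ values for each coordinate, and apply Proposition \ref{jumps} to $\zeta=(A^*,\pi_{A^*}z,x)$.

By the Schwartz--Zippel lemma, $A^*$ is not a zero of any non-zero polynomial of level less than $4$ that is simple over $z$. Hence a system of level less than $4$ for $\zeta$ consists of polynomials with $f(\cdot,z)\equiv0$. We call it an \emph{$\omega$-system}. Denote the first jumps of $\zeta$, one for each coordinate of $z$, by $\mu_1\le\mu_2\le\dots$. Polynomials of level less than $\omega$ involve only $A$ and $b$.

\begin{lemma}\label{proj}
We have $\lambda_j\le\mu_j\le\lambda_j+\omega$ and $\sum\mu_j=K(z)+n_x\omega$. For $\omega\le\lambda<\min(2,\lg p)$ the following hold.
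\begin{enumerate}
\item[(a)] In the coordinates $(A,z)$ we have $Y_\lambda(\zeta)=\A\times Z_\lambda$. The variety $Z_\lambda$ and its tangent space $T_\lambda$ at $z$ are simple over $z$.
\item[(b)] Let $\dim Z_\lambda\le d-1$ in the skew case, or $\dim Z_\lambda\le d-2$ in the full case. Then $\mu_j=\lambda_j$ whenever $\mu_j>\lambda$. In particular, $\dim Z_\lambda=0$ if $\lambda\ge1$.
\end{enumerate}
In the skew case we also have:
\begin{enumerate}
\item[(c)] If $\mu_1<\omega$ and $\dim Z_\lambda\ge d$, then $T_\lambda$ is maximal isotropic.
\item[(d)] If $T_\lambda$ is maximal isotropic, then $Z_\lambda=z+T_\lambda$ and $K(Z_\lambda)\le\mu_1+\dots+\mu_d-(d-1)\omega$.
\item[(e)] If $Z_\lambda$ is a hypersurface, then $\mu_1=\lambda_1+\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
A system of level $\lambda$ for $z$ is an $\omega$-system of level $\lambda+\omega$. The coefficients in $A$ of an $\omega$-system of level $\lambda$ form a system of level $\lambda$ for $z$. This gives the inequalities. The last $\dim\A$ jumps of $\zeta$ equal $4$, so the identity follows from Proposition \ref{jumps}. Let $f_1,\dots,f_c$ be the polynomials defining $Y=Y_\lambda(\zeta)$.

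(a) Differentiation in a direction $B\in\A$ with $z$ fixed is the operator $\partial_B-(Bx)\cdot\partial_b$ in the coordinates $(A,b,x)$. It raises weighted degrees by at most $w$. Since $\lambda\ge\omega$, the derivatives of the $f_j$ vanish on $Y$ by (\ref{vanish}). The $f_j$ generate the ideal of $Y$ at $\zeta$, so this ideal is stable under the operator. The degrees of the $f_j$ are less than $p$. Taylor's formula therefore shows that they vanish on all translates of $Y$ along $B$. As $Y$ is a component of their zero set, it is invariant under $\A$.

(b) Let $e=\dim Z_\lambda$. Let $X$ be the union of all $e$-dimensional $Z$ such that $\A\times Z$ is a component of that zero set. It is simple. By (\ref{miss}), the kernel of a general $\pi_A$ misses $X$ at infinity. Fixing such an $A$ and imposing $e$ general affine equations on $b$ gives at least $\deg X$ isolated solutions, with multiplicity. Hence
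$$\lambda_1+\dots+\lambda_c\le\lg\deg X\le\mu_1+\dots+\mu_c-n_x\omega.$$
The differences $\mu_j-\lambda_j$ are non-negative with sum $n_x\omega$, so they vanish for $j>c$.

(c) A non-zero polynomial in $(A,b)$ vanishes on $\A\times Z_\lambda$. So no $\pi_A$ maps $T_\lambda$ onto $\kk^d$, and (\ref{nondom}) applies.

(d) The scalar products of the $z$-gradients of the $f_j$, for the form dual to $\Phi$, form an $\omega$-system of level $\lambda$. Hence all tangent spaces of $Z_\lambda$ near $z$ are isotropic. In suitable hyperbolic coordinates centred at $z$, the formal germ of $Z_\lambda$ is a graph $\eta=g(\xi)$ over $T_\lambda$, with $\partial_ig_j=-\partial_jg_i$. Then $\partial_i\partial_jg_l$ is symmetric in $i,j$ and antisymmetric in $j,l$, so it vanishes. Thus $g$ has no terms of degree less than $p$. It follows that each $f_j(A,\cdot)$ vanishes on $z+T_\lambda$, which proves the first assertion.

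For the second, a general $\pi_A$ has rank at least $d-1$ on any given maximal flat, by (\ref{miss}). Fix $A$, and impose $d-1$ general affine equations on $b$ and one on $x$. Each maximal flat $\Gamma$ for which $\A\times\Gamma$ is a component of the zero set contributes an isolated solution. Now apply the weighted B\'ezout inequality.

(e) Let $h(z)$ be the product of the irreducible factors of $f_1$ that do not involve $A$. It is simple and vanishes at $z$, so $\lg\deg h\ge\lambda_1$. Write $h(z)=\tilde h(1,z,\Phi(z))$ with $\tilde h$ homogeneous of least degree $m$. Then $m\ge\frac12\deg h$, and $\tilde h(0,z,v)$ is not divisible by $\Phi(z)$. The part of $h(x,b+Ax)$ of degree $m$ in $x$ is $\tilde h(0,(x,Ax),x\cdot b)$, which is therefore non-zero. Thus $\mu_1\ge\lambda_1+\omega$.
\end{proof}

An \emph{equation for $z$} will mean a simple polynomial $G(A,b)$ of level at most $1$ with $G(A,\pi_Az)\equiv0$.

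\begin{lemma}\label{equations}
In the skew case, let $z$ be isolated. Suppose that $K(z)\le d$, or that $z$ has a non-zero equation. Then one of the following holds.
\begin{enumerate}
\item[(i)] The point $z$ lies on a maximal flat $\Gamma$ with $K(\Gamma)\le1$, and every equation for $z$ is an equation for all points of $\Gamma$.
\item[(ii)] We have $K(z)\le d$, and there are equations $G_1,\dots,G_d$ with $\det\partial_bG(A,\pi_Az)\not\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(A^*,\pi_{A^*}z)$ has $c$ jumps in $[0,1]$, with sum $\beta$. Choose $\omega>1$ smaller than its next jump and smaller than $\min(2,\lg p)$. Then $\mu_1,\dots,\mu_c$ are these $c$ jumps, and the other $\mu_j$ are at least $\omega$. Either hypothesis gives $c\ge1$; in the first case this is because $\sum\mu_j<2d\omega$.

If $\dim Z_\omega\ge d$, then Lemma \ref{proj}(c),(d) gives (i), with $K(\Gamma)\le\mu_1$. Otherwise $\dim Z_\omega=0$ by Lemma \ref{proj}(b), so
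$$\beta+(2d-c)\omega=K(z)+d\omega.$$
If this holds for two values of $\omega$, then $c=d$ and $K(z)=\beta\le d$. Proposition \ref{jumps}(c) now gives (ii).
\end{proof}

\section{Null pairs and maximal flats}

Call distinct points $z,z'\in\kk^{2d}$ a \emph{null pair} if $\Phi(z-z')=0$. If $\Gamma$ is a maximal flat and $z'\notin\Gamma$, the points of $\Gamma$ that are null to $z'$ form a hyperplane of $\Gamma$, or the empty set. In the first case they span with $z'$ a maximal flat, which we denote by $\Gamma[z']$.

\begin{proposition}\label{common}
Let $z,z'$ be a null pair of isolated points with $K(z),K(z')\le d$ and $K(z|z'),K(z'|z)>d-1$. If $d=3$, suppose that over either point the direction $[z'-z]$ is isolated, and that the other point is simple over these two data. Then some maximal flat $\Lambda$ contains $z,z'$ and satisfies $\max\{K(z|\Lambda),K(z'|\Lambda)\}>d-2$.
\end{proposition}

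\begin{proof}
By the chain rule it suffices to find $\Lambda\ni z,z'$ with $K(\Lambda|z)\le1$ or $K(\Lambda|z')\le1$. Apply Lemma \ref{equations} to $z$. In case (i), take $\Gamma$ if $z'\in\Gamma$, and $\Gamma[z']$ otherwise.

In case (ii), write $z'-z=(x,y)$. If some $G_i(A,\pi_Az')$ is not identically zero, call it $J(A)$. Otherwise put $J(A)=\det\partial_bG(A,\pi_Az)$. In the latter case the zero set of $G$ contains the distinct graphs $b=\pi_Az$ and $b=\pi_Az'$, so it is singular where they meet. Either way, $J$ is non-zero, has level at most $1$, and vanishes whenever $Ax=y$. It is simple over one of the two points. By symmetry assume that this point is $z$, and work over $z$.

Let $d=2$. If $x=0$, take $\Lambda=z+\{x=0\}$. Otherwise $Ax=y$ has a unique solution $A$. It is a root of the one-variable polynomial $J$, and we take $\Lambda=z+\ker\pi_A$.

Let $d=3$. Exchange the coordinates $x_1$ and $y_1$, and let $\hat b=\hat\pi_{\hat A}(x,y)$ be the projection in the new coordinates. Let $A_0$ be $\hat A$ with its first row and column replaced by zeros. Put $v=(1,\hat A_{21},\hat A_{31})$ and $\beta=(0,\hat b_2,\hat b_3)$. Then $\hat b_1=v\cdot x$ and $y-A_0x=y_1v+\beta$. Since $x\cdot y=0$, the skew matrix
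$$A(\hat A,\hat b)=A_0+(\beta v^{\mathsf T}-v\beta^{\mathsf T})/\hat b_1$$
maps $x$ to $y$ whenever $\hat b_1\ne0$. Every skew matrix has this form. Hence
$$\hat G(\hat A,\hat b)=\hat b_1^{\,1+\deg J}J(A(\hat A,\hat b))$$
is a non-zero polynomial, homogeneous in $\hat b$, and it is an equation for every multiple of $z'-z$.

Normalize a non-zero coordinate of $z'-z$ to be $1$, and multiply by a scalar that is generic over $(z,z')$ in a simple set of $s$ non-zero scalars. The resulting vector $u$ is isolated over $z$, and $K(u|z)=K(z'|z)+1>3$. So case (i) of Lemma \ref{equations} holds for $u$, and gives a maximal flat $\Gamma\ni u$. By homogeneity, $\hat G$ is an equation for all points of the linear span of $\Gamma$. By (\ref{nondom}), this span equals $\Gamma$. Take $\Lambda=z+\Gamma$.
\end{proof}

We next compare the projections of the whole space with those of one maximal flat. Let $z$ be isolated, let $\Lambda=z+\Lambda_0$ be a maximal flat, and let $0<\omega<\min\{1,K(\Lambda|z)\}$. Exchanging $x_1$ and $y_1$ if necessary, assume that $\Lambda_0$ meets the spaces $\ker\pi_A$ in even dimension.

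Let $\mu_j,Z_\lambda,T_\lambda$ be given by the skew case of Lemma \ref{proj}. Let $\nu_j,Z'_\lambda,T'_\lambda$ be given by the full case, applied over $\Lambda$ to $z$ as a point of $\Lambda\cong\kk^2\times\kk^{d-2}$. Thus
\begin{equation}\label{sums}\sum_{j=1}^{2d}\mu_j=K(z)+d\omega,\qquad\sum_{j=1}^d\nu_j=K(z|\Lambda)+2\omega.\end{equation}
Put $e(\lambda)=\#\{j:\mu_j>\lambda\}$ and $e'(\lambda)=\#\{j:\nu_j>\lambda\}$.

\begin{lemma}\label{wronskian}
For $\omega\le\lambda\le1$ we have $T'_\lambda\subset T_\lambda$. If $e'(\lambda)=d$, then $e(\lambda)\ge d+2$. If $e'(\lambda)=d-1$, then $e(\lambda)\ge d$, with equality only if $T_\lambda$ is maximal isotropic.
\end{lemma}

\begin{proof}
The family containing the spaces $\ker\pi_A$ is $\mathbb P^1$ for $d=2$, and is $\mathbb P^3$ for $d=3$ by the Klein correspondence. The space $\A$ is an affine chart of it. Each two-dimensional subspace of $\Lambda_0$ lies in exactly one member of the family. These members form a hyperplane, which determines $\Lambda_0$. It is not the hyperplane at infinity, since $\Lambda$ is not simple over $z$. Let $H\subset\A$ be its affine part.

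Let $f(A,z)=F(A,b,x)$ be one of the polynomials defining $\A\times Z_\lambda$. Take a simple integer $R\to\infty$ with $\lg R=\lambda-\omega$. Write $b'=y'-Cx'$ for the projections of $\Lambda$. There is a rational map $C\mapsto A_0(C)$ of bounded degree, with dense image in $H$, such that $\ker\pi_{A_0}$ contains the kernel of the projection with parameter $C$. For $\tilde z=(\tilde x,\tilde y)\in\Lambda$, the vector $\pi_{A_0}\tilde z$ then depends only on $C$ and $b'$. For $B\in\A$, expand
$$f(A_0+\tau B,\tilde z)=F(A_0+\tau B,\ \pi_{A_0}\tilde z-\tau B\tilde x,\ \tilde x)$$
in powers of $\tau$. After clearing denominators, the coefficient of $\tau^i$ has weighted degree $O(\deg_wF+iw)$ in $(C,b',x')$. It vanishes for $\tilde z=z$. Taking coefficients in $B$ as well, the terms with $i<R$ form an $\omega$-system of level $\lambda$ over $\Lambda$. They therefore vanish on $Z'_\lambda$. It follows that for $\xi\in T'_\lambda$ the polynomial $\partial_\xi f(\cdot,z)$ vanishes to order $R$ along $H$.

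Suppose that $\xi\notin T_\lambda$, and choose $f$ so that this polynomial is non-zero. The space $\mathcal V=\{\partial_\eta f(\cdot,z):\eta\in\kk^{2d}\}$ is simple over $z$. Its elements have degree at most $L$, where $L<p$ and $\lg L\le\lambda$. Consider finitely many hyperplanes, along each of which a non-zero element of $\mathcal V$ vanishes to order $R$. Restrict $\mathcal V$ to a general line. The Wronskian of a basis of the restricted space is non-zero, because $L<p$. It has degree at most $2dL$ and vanishes to order at least $R-2d$ at each hyperplane. So there are $O(L/R)$ such hyperplanes. This gives $K(\Lambda|z)\le\omega$, a contradiction.

The remaining assertions hold because $T_\lambda$ is simple over $z$ and $\Lambda$ is not. Indeed, a subspace that is not totally isotropic contains at most two totally isotropic hyperplanes, and an isotropic subspace of dimension $d-1$ lies in exactly two maximal ones.
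\end{proof}

\begin{proposition}\label{planar}
Let $z,z'\in\kk^4$ be a null pair of isolated points with $K(z),K(z')\le2$ and $K(z,z')>3$. Then some maximal flat $\Lambda\ni z,z'$ satisfies $\max\{K(z|\Lambda),K(z'|\Lambda)\}>1$.
\end{proposition}

\begin{proof}
For some $\theta>0$, both $K(z|z')$ and $K(z'|z)$ are at least $1+\theta$. Take $\Lambda$ from Proposition \ref{common}. We may assume that $\kappa=K(z|\Lambda)\ge K(z'|\Lambda)$ and $0<\kappa\le1$. Then $K(\Lambda|z)\ge1+\theta-\kappa$. Choose $\omega$ with $1-\kappa<\omega<\min\{1,1+\theta-\kappa\}$. Lemma \ref{wronskian} gives $e\ge2e'$ on $[\omega,1]$, and (\ref{sums}) gives $\int_\omega^\infty e'\ge\kappa$.

Suppose that $\mu_1\ge\omega$. Then $\int_\omega^\infty e\le2(1-\omega)$. If $\nu_2\le1$, this contradicts $\kappa>1-\omega$. If $\nu_2>1$, then $\mu_3,\mu_4>1$, which is again impossible.

Hence $\mu_1<\omega$. Since $e(\omega)\ge2$, Lemma \ref{proj} shows that $\Gamma=Z_\omega$ is a maximal flat with $K(\Gamma)<\omega$. It is simple over $z$, and it shares a line with $\Lambda$. If $z'\notin\Gamma$, then $\Lambda=\Gamma[z']$, and so $K(z|z')\le K(\Gamma)+\kappa<1+\theta$. This is false. Thus $z'\in\Gamma$ and $K(z'|\Gamma)\ge K(z'|z)>1$.
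\end{proof}

\section{Rich rigid motions and directions}\label{standing}

Let $s=\lceil N^{2/3}\rceil$, so that $\lg\#E=3/2$. Let $l_1\le l_2\le l_3$ be the jumps of a generic point of $E$, and let $F_1,F_2,F_3$ be given by Proposition \ref{jumps}. Replace $E$ by its simple subset of non-singular zeros of $(F_1,F_2,F_3)$. This does not change $\lg\#E$, and
$$l_1+l_2+l_3=\tfrac32,\qquad l_1+l_2\le1.$$
Every $P\in E$ with $K(P)=3/2$ now has the jumps $l_j$. For a generic tuple of points of $E$, the variety $Y_\lambda$ is the product of those of the points. Both facts follow from Proposition \ref{jumps}(a).

In this section we assume that
\begin{equation}\label{hyp}\lg\max_{\Pi\text{ a plane}}\#(E\cap\Pi)<\tfrac32,\qquad l_3\le1,\qquad\lg(M(E)S(E))\le\tfrac32.\end{equation}
By the first assumption,
\begin{equation}\label{noplane}\text{if $P\in E$ and $K(P|c)=\tfrac32$, then $P$ lies on no plane that is simple over $c$.}\end{equation}

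Identify $\kk^3\oplus\kk^3$, carrying the form $\|u\|-\|v\|$, with $(\kk^6,\Phi)$. A maximal flat is either the graph of an isometry, or it projects onto an isotropic plane with isotropic lines as fibres. Hence $K(z|\Lambda)\le3/2$ for every $z\in E\times E$ and every maximal flat $\Lambda\ni z$. The jumps of any $z\in E\times E$ are at most $l_1,l_1,l_2,l_2,l_3,l_3$, so $z$ is isolated.

\subsection{Rich motions}

\begin{proposition}\label{rich}
Let $z\in E\times E$ lie on a maximal flat $\Lambda$, and let $r=K(z|\Lambda)>1$. Then $K(\Lambda|z)\le3-2r$.
\end{proposition}

\begin{proof}
Otherwise choose $\omega$ with $0\le3-2r<\omega<\min\{1,K(\Lambda|z)\}$, and use the notation of Lemma \ref{wronskian}. We have $e'(\omega)\ge2$. Indeed, if $\nu_2\le\omega$, then $\nu_3\ge r>1$ and $e'(1)=1$, contrary to Lemma \ref{proj}(b). The same part of that lemma shows that $e(1)\le2$ implies $e(1)=0$.

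\emph{Case 1: there is $\lambda\in[\omega,1]$ with $e'(\lambda)\ge2$ and $e(\lambda)\le3$.} By Lemmas \ref{wronskian} and \ref{proj}(d), $\Gamma=Z_\lambda$ is a maximal flat, and
$$\mu_4+\mu_5+\mu_6\le K(z)-K(\Gamma)+\omega\le\tfrac32+\omega<3.$$
So $e(1)=0$, and $\mu_4,\mu_6\in[\omega,1]$. Lemma \ref{wronskian} at these two levels gives $\nu_2\le\mu_4$ and $\nu_3\le\mu_6$. Hence $r+2\omega\le2\mu_4+\mu_6\le\frac32+\omega$. This gives $\omega\le\frac32-r\le3-2r$, a contradiction.

\emph{Case 2: on $[\omega,1]$, $e'\ge2$ implies $e\ge4$.} Then $e(\omega)\ge4$, so $\mu_1\ge\omega$ by Lemma \ref{proj}(c). Since $\sum\mu_j\le3+3\omega$, we have $e(1)\le2$. Thus all $\mu_j$ lie in $[\omega,1]$. Lemma \ref{wronskian} and the case assumption give
$$\nu_1\le\mu_2,\qquad\nu_2\le\mu_3,\qquad\nu_3\le\mu_6.$$
Write $\mu_j=\lambda_j+\sigma_j$, where $\lambda_j$ are the jumps of $z$. Then $0\le\sigma_j\le\omega$ and $\sum\sigma_j=3\omega$. We claim that
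$$2\mu_2\le2l_1+\sigma_1+\sigma_2,\qquad2\mu_3\le2l_2+\sigma_3+\sigma_4,\qquad2\mu_6\le2l_3+\sigma_5+\sigma_6.$$
The second inequality holds because $\mu_3\le\mu_4$. The first is clear if $\mu_1=\mu_2$, and otherwise $\sigma_1=\omega\ge\sigma_2$ by Lemma \ref{proj}(e). The third is clear if $\mu_5=\mu_6$, and otherwise $\sigma_6=0$ by Lemma \ref{proj}(b). Adding them gives $2(r+2\omega)\le3+3\omega$, a contradiction.
\end{proof}

\subsection{Directions}

We first need a version of Beck's theorem \cite{Be} that allows more than $p$ points.

\begin{lemma}\label{beck}
Let $c\in\{2,3\}$, $l_1>0$ and $n=l_1+\dots+l_c$. Let $X\subset\kk^c$ be the set of non-singular zeros of simple polynomials $G_1,\dots,G_c$ of levels at most $l_1,\dots,l_c$. If $x,x'\in X$ and $K(x,x')=2n$, then the line $\ell'$ through them satisfies $\lg\#(X\cap\ell')=0$.
\end{lemma}

\begin{proof}
We have $\lg\#X\le n$. A point $y\in X$ with $K(y|a)=n$ lies on no hyperplane that is simple over $a$, since otherwise its jumps over $a$ would sum to at most $n-l_1$.

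Suppose that $\kappa=\lg\#(X\cap\ell')>0$. The points of $X$ joined to $x$ by lines this rich form a set that is simple over $x$ and contains $x'$. Take $x''$ generic in it over $(x,x')$, and let $\ell''$ be the line through $x$ and $x''$. Then $K(x,x',x'')=3n$. By the remark on hyperplanes, $dG_1(x)$ does not vanish on $x'-x$. A second application shows that the differential of $(G_1,G_2)$ at $x$ maps $x'-x$ and $x''-x$ to independent vectors. So the three points span a plane $\Pi$. By symmetry each of them is a non-singular zero of $(G_1,G_2)$ restricted to $\Pi$.

Counting pairs of points gives $K(\ell')\le2n-2\kappa$. Hence $K(x,x'|\ell',x'')=2\kappa$, and therefore
$$K(x|\ell',\Pi)=K(x'|\ell',\Pi)=\kappa.$$
In the same way $K(x|\ell'',\Pi)$ and $K(x''|\ell'',\Pi)$ are positive. It follows that a line $\ell_0$ that is simple over $\Pi$ contains none of the three points. Indeed, it differs from $\ell'$ or from $\ell''$, so it misses $x$. Then it differs from both, so it misses $x'$ and $x''$.

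Start with the points of $X\cap\Pi$ at which $(G_1,G_2)|_\Pi$ is non-singular. Repeatedly delete a line containing more than half of the remaining points. There are $O(\log s)$ steps, so each deleted line is simple over $\Pi$. The final set $X_\Pi$ therefore contains $x,x',x''$, and $m=\lg\#X_\Pi\le l_1+l_2<\lg p$. A positive proportion of its triples span $\Pi$. Counting triples gives $K(\Pi)\le3n-3m$. Hence $K(x,x'|\Pi)=2m$ and $K(\ell'|\Pi)=2m-2\kappa$.

On the other hand, $\lg\#(X_\Pi\cap\ell')=\kappa$, so (\ref{ST}) gives $K(\ell'|\Pi)\le\max\{2m-3\kappa,m-\kappa\}$. Thus $m=\kappa$, and $\ell'$ is simple over $\Pi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{directions}
Let $P,P'\in E$ with $K(P,P')=3$, and let $u=P'-P$. Then $\|u\|\ne0$, the direction $[u]$ is isolated over $P$, and $P'$ is simple over $(P,[u])$.
\end{lemma}

\begin{proof}
Suppose that $\|u\|=0$. Choose four points in turn, generic over $P$ and the earlier choices, in $\{x\in E:\|x-P\|=0\}$. They have joint entropy $6$ over $P$. By (\ref{noplane}) they are affinely independent, so they determine $P$. Their entropy is then greater than $6$, which is impossible.

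Put $\phi(P,P')=(P,u_2/u_1,u_3/u_1)\in\kk^5$, noting that $u_1\ne0$ by (\ref{noplane}). Let $y=\phi(P,P')$, $f(\lambda)=\dim Y_\lambda(y)$ and $g(\lambda)=\#\{j:l_j>\lambda\}$. By (\ref{vanish}), $\phi$ maps $Y_\lambda(P)\times Y_\lambda(P')$ into $Y_\lambda(y)$. The kernel of its differential is spanned by $(0,u)$. For $\lambda\ge l_1$, the vector $u$ is not tangent to $Y_\lambda(P')$, by (\ref{noplane}). Thus $f\ge2g-1$ everywhere, and $f\ge2g$ on $[l_1,\infty)$. Moreover,
$$\int_0^\infty f=K(y)\le3=\int_0^\infty2g.$$
It suffices to find $\lambda\in[l_1,1]$ with $\int_0^\lambda f\ge\int_0^\lambda2g$. For then $K(y)=3$ and $f=2g$ on $[\lambda,\infty)$, so that $f(1)=0$.

This is trivial if $l_1=0$, so let $l_1>0$. We have $\int_{l_1}^\infty(f-2g)\le l_1$, and both functions are integer-valued and right-continuous. Hence $f(\lambda)=2g(\lambda)$ for some $\lambda\in[l_2,l_1+l_2]$. Put $e=g(\lambda)\in\{0,1\}$, $c=3-e$ and $n=l_1+\dots+l_c$. By B\'ezout's theorem, $Y_\lambda(y)$ is a component of a simple variety $V$ of pure dimension $2e$ with
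$$\lg\deg V\le\int_0^\lambda f-2e\lambda.$$
Since $\int_0^\lambda2g=2n+2e\lambda$, it remains to prove that $\lg\deg V\ge2n$.

If $e=0$, let $L=\kk^3$. If $e=1$, let $L$ be a simple plane in general position with respect to $V$ and to the components of $\{F_1=F_2=0\}$ that meet $E$. The pairs consisting of a point of $L$ and a direction in $L$ form a flat of codimension $2e$ in $\kk^5$. By a dimension count, it meets $V$ in a finite set, which has at most $\deg V$ points.

Applying (\ref{bezout}) over $Y_\lambda(P)$ gives $K(Y_\lambda(P))+\lg\deg Y_\lambda(P)\ge n$, and the same holds for $P'$. Choose $(x,x')$ generic over $(P,P')$ in $(Y_\lambda(P)\cap L)\times(Y_\lambda(P')\cap L)$. Each of the two points determines its component, so $K(x,x')\ge2n$. They are non-singular zeros of $(F_1,\dots,F_c)$ on $L$. Lemma \ref{beck} gives $K(\phi(x,x'))=2n$. As $\phi(x,x')$ lies in the finite set above, $\lg\deg V\ge2n$.
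\end{proof}

\section{Counting triangles: proof of Theorems \ref{main} and \ref{real}}

In both proofs we take a sequence of counterexamples, so that $N\to\infty$ and $\lg\#\T(E)<3$. We prepare $E$ as at the start of Section \ref{standing}.

\subsection{Proof of Theorem \ref{main}}

We have $\lg p>1$. The set $E$ lies on a curve of degree at most $\deg F_1\deg F_2$, so (ii) gives $\frac32\le l_1+l_2+1$, that is, $l_3\le1$. Thus (\ref{hyp}) holds. The rest of the proof uses only this.

By Lemma \ref{entropy}(c),(d) there are triples $(P_0,P_1,P_2)$ and $(Q_0,Q_1,Q_2)$ in $E^3$, each of entropy $9/2$, that have the same side lengths and have joint entropy at least $9-\lg\#\T(E)$. The points $z_i=(P_i,Q_i)$ are pairwise null, and
\begin{equation}\label{six}K(z_0,z_1,z_2)>6.\end{equation}
Number them so that $K(z_0)\ge K(z_1),K(z_2)$.

For $i\ne j$ write $z_j-z_i=(u,v)$. Since $\|u\|=\|v\|\ne0$, the direction $[u:v]$ is determined by $[u]$ and $[v]$ through a non-trivial quadratic equation. By Lemma \ref{directions}, this direction is isolated over $z_i$, and $z_j$ is simple over it and $z_i$.

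We claim that $K(z_i|z_0)\le2$ for $i=1,2$. Otherwise $K(z_0|z_i)\ge K(z_i|z_0)>2$, and Proposition \ref{common} gives a maximal flat $\Lambda$ through both points. Name them $z,z'$ so that $r=K(z|\Lambda)\ge K(z'|\Lambda)$. Then $r>1$, and Proposition \ref{rich} gives $K(z'|z)\le(3-2r)+r<2$. This is a contradiction.

Now work over $z_0$. Choose simple hyperbolic coordinates in which both $z_i-z_0$ have $x_1\ne0$. Their directions can be written as
$$x=(1,\bar x_i),\qquad y=(-\bar x_i\cdot\bar y_i,\ \bar y_i),\qquad\bar z_i=(\bar x_i,\bar y_i)\in\kk^4.$$
They are orthogonal, and they are distinct because $P_0,P_1,P_2$ are not collinear. So $\bar z_1,\bar z_2$ is a null pair. Over $z_0$ these points are isolated and have entropy at most $2$. By (\ref{six}) their joint entropy exceeds $3$.

A maximal flat of $\kk^4$ corresponds in this chart to a maximal isotropic subspace of $\kk^6$. Proposition \ref{planar} therefore gives a maximal flat $\Lambda\ni z_0,z_1,z_2$ with $r=\max_iK(z_i|\Lambda)>1$. Let $z$ attain the maximum. By Proposition \ref{rich},
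$$K(z_0,z_1,z_2)\le K(z)+K(\Lambda|z)+2r\le6.$$
This contradicts (\ref{six}). \qed

\subsection{Proof of Theorem \ref{real}}

If the first condition in (\ref{hyp}) fails, the planar theorem of \cite{GK,Ru} gives a contradiction. The third holds because $M(E)=1$. So we may assume that $l_3>1$, and (\ref{noplane}) is still available. Put $n=l_1+l_2<\frac12$.

Take a generic tuple $(P_0,\dots,P_5)\in E^6$, and let $C_i$ be the curve $Y_1(P_i)$. By (\ref{bezout}), and by counting components of comparable degree, $K(C_i)+\lg\deg C_i=n$. Moreover $\lg\#(E\cap C_i)\ge\frac32-n>2n$. By B\'ezout's theorem, $C_i$ equals its complex conjugate. Let $\xi_i\ne0$ be a real tangent vector to $C_i$ at $P_i$. By (\ref{noplane}), the numbers $\alpha_{ij}=\xi_i\cdot(P_i-P_j)$ are non-zero for $i\ne j$.

Let $\gamma\in\T(E)$ be the triple of side lengths of $P_0P_1P_2$. The side-length map on $C_0\times C_1\times C_2$ has rank at least two at this triple, since $\alpha_{ij}\ne0$. By (\ref{vanish}), two jumps of $\gamma$ are at least $l_3$. The remaining jump is less than $3-2l_3=2n<1$. So the closure $\Sigma$ of the image of this map is a surface, and it is a component of the zero set of a simple polynomial of level less than $2n$. Hence
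\begin{equation}\label{surface}K(\Sigma)<2n.\end{equation}

The same argument shows that the rank is two for every triple of indices. The ratios $-\alpha_{ji}/\alpha_{ij}$ therefore multiply to $1$ around every triangle. So there are $c_i\ne0$ with $(c_i\xi_i-c_j\xi_j)\cdot(P_i-P_j)=0$ for all $i,j$. The six points span $\R^3$, so the vectors $c_i\xi_i$ are the values of an infinitesimal rigid motion $\mathcal K$. Up to a scalar, $\mathcal K$ is simple over $(P_0,P_1,P_2)$ and also over $(P_3,P_4,P_5)$. By the chain rule it is simple.

The polynomials $\mathcal KF_1$ and $\mathcal KF_2$ vanish at $P_i$, hence on $C_i$. So the $C_i$ are integral curves of $\mathcal K$. A helix lies on no algebraic curve, and by (\ref{noplane}) no $P_i$ lies on an axis of $\mathcal K$. Thus the $C_i$ are parallel lines or coaxial circles, and $K(C_0,C_1,C_2)=3n$.

For parallel lines, let $a_{ij}$ be the squared distances between them. Then
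$$\Sigma=\{(a_{01}+u^2,\ a_{12}+v^2,\ a_{20}+(u+v)^2)\}$$
is a quadratic cone with vertex $a=(a_{01},a_{12},a_{20})$. Apply the planar theorem to a perpendicular cross-section of the parallel components of $\{F_1=F_2=0\}$ that meet $E$. With Lemma \ref{entropy}(d) it gives $3n+(3n-K(a))\le4n$. So $K(\Sigma)\ge2n$.

For coaxial circles with radii $r_i$ and heights $h_i$, the squared sides are $a_{ij}-b_{ij}\cos(\theta_i-\theta_j)$, where
$$a_{ij}=r_i^2+r_j^2+(h_i-h_j)^2,\qquad b_{ij}=2r_ir_j.$$
The three cosines fill out the cubic surface $1+2XYZ=X^2+Y^2+Z^2$. Its singular points are the four points $(\pm1,\pm1,\pm1)$ with product $1$. Hence $\Sigma$ determines the numbers $a_{ij}\pm b_{ij}$. Together with $C_0$ it determines $C_1$ and $C_2$ up to boundedly many choices. Again $K(\Sigma)\ge2n$.

Both cases contradict (\ref{surface}). \qed

\section{Large sets and proof of Theorem \ref{large}}\label{largesec}

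We may assume that $\epsilon<1/k$ and that $N$ is comparable to $p^{3-\gamma}$, where $\gamma=\frac2k-\epsilon<\frac23$. For $g\in SO_3(\F_p)\ltimes\F_p^3$ put $r(g)=\#(E\cap g^{-1}E)$. Its mean is $\bar r=N^2/p^3$. By the Cauchy--Schwarz inequality it suffices to prove that
\begin{equation}\label{moment}\sum_gr(g)^{k+1}\lesssim p^6\bar r^{\,k+1}.\end{equation}
The stabilizer in $SO_3(\F_p)$ of a non-zero vector has $O(p)$ elements. Plancherel's theorem therefore gives $\sum_g(r(g)-\bar r)^2\lesssim p^4N^2$, as in \cite{BHIPR}. Since $k\gamma\le2$, this handles all terms with $r(g)\le Np^{-\gamma/(k-1)}$.

For $0\le\theta\le\gamma/2$ we shall show that
\begin{equation}\label{tail}\#\{g:r(g)\ge Np^{-\theta}\}\lessapprox p^{4-\gamma+3\theta}.\end{equation}
A dyadic sum then bounds the remaining terms by $\lessapprox p^{4-\gamma}N^{k+1}$. This proves (\ref{moment}), because $k\gamma<2$.

Take $s=p$. Let $g$ be generic in the set in (\ref{tail}), with linear part $A$. Let $P$ be generic over $g$ in $E\cap g^{-1}E$, and put $z=(P,gP)$. The chain rule gives $K(g)\le3-\gamma+\theta+K(A|z)$. So we must show that $K(A|z)\le1+2\theta$. Let $v$ be generic over $(g,z)$ among the $p^2-1$ non-zero isotropic vectors. Since $1+2\theta<2$, it is enough to prove that
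\begin{equation}\label{two}\min\{K(A|z),2\}\le K(Av|v,z)\le1+2\theta.\end{equation}

The lower bound comes from quasirandomness, as in \cite{Go}. The group $SO_3(\F_p)\cong PGL_2(\F_p)$ has two one-dimensional representations, and its other irreducible representations have dimension at least $p-1$. Its permutation representation on the non-zero isotropic vectors is induced from the unipotent subgroup, and has multiplicities at most two. By Plancherel's theorem on the group, every subset $\mathcal G$ satisfies
$$\#\{(A_1,A_2,v_1):A_1,A_2\in\mathcal G,\ \|v_1\|=0,\ v_1\ne0,\ A_1v_1=A_2v_1\}\lesssim(\#\mathcal G)^2+p^2\#\mathcal G.$$
Take $\mathcal G\ni A$ simple over $z$ with $\lg\#\mathcal G=K(A|z)$. Lemma \ref{entropy}(d), applied to the map $(A,v)\mapsto(v,Av)$, gives the lower bound in (\ref{two}).

For the upper bound, let $\ell$ be the line through $P$ in the direction $v$, and let $\ell'=g\ell$. The Gauss sum formula shows that the non-trivial character sums over the cone $\|x\|=0$ are at most $p$ in modulus. So any $E_1\subset\F_p^3$ contains $O((\#E_1)^2/p+p\#E_1)$ pairs at distance zero. We have $K(P)\ge3-\gamma-\theta>2$ and $K(\ell|P)=1$. Lemma \ref{entropy}(d) therefore gives $K(P|\ell)\le K(P)-2\le1-\gamma$. The same bound holds for $K(gP|\ell')$.

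Work over $(\ell,\ell')$ in the plane $\ell\times\ell'$, and let $h$ be the graph of $g$ restricted to $\ell$. Put $a=K(z)$ and $b=K(z|h)$, both over $(\ell,\ell')$. Then $a\le2(1-\gamma)$. Since there are only $p^2$ lines in the direction $v$,
$$b\ge1-\gamma-\theta>\max\{0,a-1\}.$$
Thus (\ref{ST}) gives $K(h)+b\le\max\{\frac23(a+K(h)),a\}$. Consequently
$$K(h|z)=K(h)+b-a\le\max\{a-2b,0\}\le2\theta.$$
Given $z$ and $v$, there are $p+1$ choices for $\ell'$, and $h$ then determines $Av$. This proves (\ref{two}). \qed

\section{Isotropic sets and the sharpness of the results}\label{examples}

Over $\F_p$, the form $\|\cdot\|$ is a multiple of $y^2-xz$ in suitable coordinates. This form is preserved by the maps
$$\psi_t(x,y,z)=(x,\ y+tx,\ z+2ty+t^2x),\qquad t\in\F_p,$$
which act freely off the isotropic line $x=y=0$.

First let $E$ be the integer box $|x|\le L^{1/2}$, $|y|\le L$, $|z|\le L^{3/2}$, with $p$ large. It has about $L^3$ points and satisfies (i) and (ii) of Theorem \ref{main} for small $\epsilon$. A triangle is described by two difference vectors. The maps $\psi_t$ with $|t|\le L^{1/2}$ send these into a bounded dilate of the box. Hence $\#\T(E)\lesssim N^2/L^{1/2}$, which is about $N^{11/6}$. So (iii) cannot be dropped.

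Next let $E$ consist of all points with $x\in\{1,\dots,a\}$, so that $N=ap^2$. Translate the first point of a $(k+1)$-tuple to the origin, and use the action of the maps $\psi_t$. This gives
$$\#\T_k(E)\lesssim(ap^2)^k/p=a^kp^{2k-1}.$$
The right side is $o(p^{3k-3})$ when $a=o(p^{1-2/k})$. So the exponent $3-2/k$ in Theorem \ref{large} cannot be lowered.

\end{document}
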